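\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,amsthm,hyperref}
\numberwithin{equation}{section} \allowdisplaybreaks
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]
\newcommand{\dv}{\mathrm{div}\,}
\newcommand{\ve}{\varepsilon}
\newcommand{\tw}{\widetilde w}
\newcommand{\bw}{\overline w}
\newcommand{\bg}{\overline g}

\begin{document}

\title{Blow-up results for viscous, heat-conducting 2-D fluid without vacuum}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that smooth solutions of the 2-D full Navier-Stokes equations for an
ideal gas can blow up in finite time, with no vacuum, boundary or external
force. The adiabatic exponent is any $\gamma\in(1,\frac32)$. The shear viscosity
is positive, while the bulk viscosity and the thermal conductivity are
nonnegative functions of the temperature which vanish at absolute zero. The data
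are radial and have zero temperature at the center. Within this class the
blow-up is stable. The velocity and the temperature remain bounded, and the
central density is
$(T^*-t)^{-2}|\log(T^*-t)|^{\frac{6-4\gamma}{7-4\gamma}+o(1)}$.
We also find the blow-up profile.\\
\textbf{Keywords:} Compressible Navier-Stokes equations; Two dimensions;
Blow-up; Stability.\\
\textbf{AMS Subject Classification:} 35Q30; 35B44; 76N10.
\end{abstract}

\section{Introduction}\label{S1}

A viscous, heat-conducting gas filling the plane obeys the Navier-Stokes
equations
\begin{gather}
\rho_t+\dv(\rho u)=0,\label{mass}\\
(\rho u)_t+\dv(\rho u\otimes u)+\nabla p=\nu\,\dv\mathbb S,\label{mom}\\
(\rho e)_t+\dv(\rho eu)+p\,\dv u
=\nu\,\mathbb S:\nabla u+\nu\,\dv(\kappa\nabla\theta)\label{ener}
\end{gather}
in $(0,T)\times\mathbb R^2$, to which we add the far field condition
\begin{equation}\label{far}
(\rho,u,\theta)(t,x)\to(1,0,0)\quad\textrm{as }|x|\to\infty .
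\end{equation}
The unknowns are the density $\rho$, the velocity $u$ and the temperature
$\theta$. The gas is ideal and polytropic, so that the pressure, the internal
energy and the viscous stress are
$$
p=\rho\theta,\qquad e=\frac{\theta}{\gamma-1},\qquad
\mathbb S=\mu(\nabla u+\nabla u^\top)+\lambda(\dv u)I .
$$
The constant $\nu>0$ is the inverse of the Reynolds number. The coefficients
$\mu,\lambda,\kappa\in C^\infty([0,\infty))$ are functions of $\theta$. They
satisfy the physical restrictions of two space dimensions,
\begin{equation}\label{coef1}
\mu>0,\qquad \zeta:=\mu+\lambda\geq0,\qquad \kappa\geq0 .
\end{equation}
We normalize $\mu(0)=1$, and we assume that the bulk viscosity $\zeta$ and the
thermal conductivity $\kappa$ vanish at absolute zero:
\begin{equation}\label{coef2}
\zeta(0)=\kappa(0)=0 .
\end{equation}
Both may be positive at every positive temperature. One example is
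$\mu=-\lambda=1$, for which $\dv\mathbb S=\Delta u$, together with
$\kappa=\kappa_0\theta^n$, where $\kappa_0\geq0$ and $n\geq1$ is an integer.

Whether large smooth solutions stay smooth depends on the dimension. In one
dimension they do for constant viscosity and positive initial density and
temperature. See Kazhikhov and Shelukhin \cite{KS} for constant $\kappa$, and
Pan and Zhang \cite{PZ} for $\kappa=\theta^n$.

The first negative results rely on vacuum. Z. Xin \cite{Xin} excluded global
solutions in high order Sobolev spaces when $\kappa=0$ and the density has
compact support. Related theorems are in \cite{CJ,LX,XY}. For coefficients
depending on the state of the gas, T. Zhang and D. Fang \cite{ZF} constructed
local strong solutions with vacuum in three dimensions. They also bounded, in any
dimension, the life span of smooth solutions with bounded entropy, compactly
supported density and nonzero momentum. Their two theorems concern different
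classes of solutions. Indeed, Li, Wang and Xin \cite{LWX} showed that a class of
the second kind may contain no solution even for a short time. Such results
therefore do not exhibit a solution which becomes singular.

In three dimensions, singular solutions were constructed by Merle, Rapha\"el,
Rodnianski and Szeftel \cite{MRRS} for isentropic gases; see also
\cite{BCG,CGSS,SWWZ}. Gu and Huang \cite{GH} recently treated the full system
with constant coefficients. These solutions follow an imploding self-similar
Euler flow, along which the dissipation becomes negligible. Their data are
selected so as to suppress unstable modes, and the underlying Euler flows are
unstable \cite{CRS}. For non-isentropic Euler implosions with better stability
properties, see \cite{CSV}.

This method is not available in two dimensions. Shao, Wang, Wei and Zhang
\cite{SWWZ} point out that the viscosity is then negligible for none of the
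admissible isentropic profiles, and they record the 2-D isentropic problem as
open. On the other hand, large 2-D solutions are global when the bulk viscosity
grows suitably with the density. This is due to Vaigant and Kazhikhov \cite{VK}
in the barotropic case, and to Lei and Song \cite{LS} for the full system with
degenerate conductivity. As far as we know, no smooth vacuum-free solution of the
unforced equations for a viscous ideal gas in $\mathbb R^2$ has been shown to
become singular. In this paper, we prove that this happens for an explicit class
of data.

Throughout the paper, $\mathcal S$ is the Schwartz space on $\mathbb R^2$. A
\emph{smooth solution} on $[0,T)$ is one with
$$
(\rho-1,u,\theta)\in C^1([0,T);\mathcal S),\qquad\rho>0,\qquad\theta\geq0 .
$$
The Cauchy problem has a unique maximal solution in this class (Lemma
\ref{Lloc}), and we denote its life span by $T^*$. We consider radial functions
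$\rho_0$, $\theta_0$ and a radial field $u_0=v_0(|x|)\frac{x}{|x|}$ with
\begin{equation}\label{data1}
(\rho_0-1,u_0,\theta_0)\in\mathcal S,\qquad \rho_0>0,\qquad
0\leq\theta_0(x)\leq C|x|^4 .
\end{equation}
We require that the compression be strongest at the center, in a nondegenerate
way:
\begin{equation}\label{data2}
v_0'(0)=-\frac1{T_0}<0,\qquad v_0'''(0)>0,\qquad
v_0'(r)>v_0'(0)\ \textrm{ for all }r>0 .
\end{equation}

Our main result is the following.

\begin{thm}\label{T1}
Let $1<\gamma<\frac32$, and assume (\ref{coef1})-(\ref{data2}). Then there are
constants $\nu_0,C>0$ such that, for every $\nu\in(0,\nu_0]$, the smooth solution
of (\ref{mass})-(\ref{far}) with
\begin{equation}\label{init}
(\rho,u,\theta)|_{t=0}=(\rho_0,u_0,\nu\theta_0)
\end{equation}
has a finite life span $T^*\in[T_0,T_0+C\nu]$. On $[0,T^*)\times\mathbb R^2$ it
satisfies
\begin{equation}\label{bounds}
\rho\geq C^{-1},\qquad |u|\leq\|u_0\|_{L^\infty}+C\nu,\qquad 0\leq\theta\leq C\nu,
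\end{equation}
while
$$
\lim_{t\nearrow T^*}\rho(t,0)=\infty .
$$
The blow-up is stable: the same $\nu_0$ and $C$ serve for all radial triples
which satisfy (\ref{data1}) and are close to $(\rho_0,u_0,\theta_0)$ in the
topology of $\mathcal S$.
\end{thm}

\begin{rem}
The assumptions hold for $\rho_0\equiv1$, $u_0=-xe^{-|x|^2}$, and either
$\theta_0\equiv0$ or $\theta_0=|x|^4e^{-|x|^2}$. In the second case the
temperature vanishes at one point only. The range of $\gamma$ contains the
diatomic value $\frac75$.
\end{rem}

\begin{rem}
If $(\rho,u,\theta)$ solves (\ref{mass})-(\ref{far}), then
$(\rho,u,\theta)(Lt,Lx)$ solves the same system with $\nu/L$ in place of $\nu$.
Hence stable blow-up occurs for \emph{every} $\nu>0$.
\end{rem}

We can also describe the singularity.

\begin{thm}\label{T2}
For the solution of Theorem \ref{T1} we have, as $t\nearrow T^*$,
\begin{equation}\label{rate}
(T^*-t)\nabla u(t,0)\to-I,\qquad
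\rho(t,0)=\frac{|\log(T^*-t)|^{\frac{6-4\gamma}{7-4\gamma}+o(1)}}{(T^*-t)^2}.
\end{equation}
Moreover, let
$$
c_\gamma=\frac{28-16\gamma}{3-2\gamma},\qquad
R(t)^2=\frac{2c_\gamma\nu\,(T^*-t)|\log(T^*-t)|}{\rho(t,0)} .
$$
Then at the points $|x|=R(t)(\xi+\xi^3)$, uniformly for $\xi>0$ in bounded sets,
\begin{equation}\label{profile}
\frac{\rho(t,x)}{\rho(t,0)}\to\frac1{(1+\xi^2)(1+3\xi^2)},\qquad
(T^*-t)\frac{u(t,x)\cdot x}{|x|^2}\to-\frac1{1+\xi^2}.
\end{equation}
\end{thm}

\begin{rem}
Friction heats the gas even if $\theta_0\equiv0$. In the collapsing core the
resulting pressure has the same order $\nu(T^*-t)^{-1}$ as the viscous stress.
This is why $\gamma$ enters (\ref{rate}). The restriction $\gamma<\frac32$ is the
condition for the equation (\ref{etajet}) below to be damped.
\end{rem}

\begin{rem}
The proof needs the center to stay at zero temperature, and this is the purpose
of (\ref{coef2}) and of the last condition in (\ref{data1}). We do not decide the
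2-D problem for strictly positive temperature, for $\zeta(0)>0$ or $\kappa(0)>0$,
or for isentropic gases. We also make no claim about non-radial perturbations.
\end{rem}

Let us explain the idea. Under (\ref{data2}), freely moving particles focus at
the origin at time $T_0$. The compression at the center of a radial flow is
isotropic, so shear viscosity produces no heat there, and $\theta=O(|x|^4)$ at
all times. We write $u=-hx$ and use the mass as the space variable. Then $h$
solves a quasilinear heat equation with the source $h^2$, coupled to the
temperature. In two dimensions the viscosity is exactly critical for the
focusing, so everything depends on the drift of the inverse Reynolds number $\ve$
of the core. We find that, in logarithmic time,
$$
\frac{d\ve}{ds}=-\Big(12+\frac{8(\gamma-1)}{3-2\gamma}+o(1)\Big)\ve^2 .
$$
The first term comes from the viscosity and the second from the pressure. Both
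make $\ve$ decrease.

Several techniques are borrowed. A law of this type is classical for the
semilinear heat equation \cite{BK,MZ}. Deriving it from normalization conditions
at the origin, with the diffusion treated as a perturbation, follows Hou, Nguyen
and Wang \cite{HNW}. The damping of high derivatives in similarity variables is
used as in \cite{MRRS,BCG}. A pressureless collapse was perturbed in Lagrangian
variables by Guo, Had\v zi\'c and Jang \cite{GHJ} for the Euler-Poisson system.

The plan is as follows. In Section \ref{S2} we derive the rescaled problem.
Section \ref{S3} contains the \textit{a priori} estimates for it. In Section
\ref{S4} we supply the local existence theory, which has to allow for the
degeneracy of $\kappa$. Theorems \ref{T1} and \ref{T2} are proved in Section
\ref{S5}.

\section{The rescaled problem}\label{S2}

Let $(\rho,u,\theta)$ be the smooth solution with the data (\ref{init}). By
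uniqueness it is radial. We put
$$
a=\gamma-1,\qquad r=|x|,\qquad u=-hx,\qquad A=\frac{r^2}{2},\qquad
z=\int_0^r\rho(t,r')r'dr' .
$$
Radial Schwartz functions are Schwartz functions of $A\in[0,\infty)$, and hence
of $z\in[0,\infty)$. We take $(t,z)$ as independent variables. Then $\partial_t$
is the material derivative, $\partial_r=\rho r\partial_z$, and
$$
A_z=\frac1\rho,\qquad A_t=-2hA .
$$
Let
$$
g=\frac{zA_z}{A},\qquad q=\frac1g .
$$
Thus $g$ is the mean density of a disc divided by the density at its rim. It is
smooth and positive, $g(t,0)=1$, and $\partial_z^j(g-1)=O(z^{-1-j})$ as
$z\to\infty$.

The trace-free part of $\nabla u$ has the radial and angular eigenvalues
$\pm\frac12\Sigma$, where
$$
\Sigma=-rh_r=-2zqh_z,\qquad\textrm{and}\qquad \dv u=-2(h+zqh_z).
$$
The radial component of $\dv\mathbb S$ is
$(\mu\Sigma+\zeta\,\dv u)_r+2\mu\Sigma/r$. Also
$\mathbb S:\nabla u=\mu\Sigma^2+\zeta(\dv u)^2$, and the radial acceleration is
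$-r(h_t-h^2)$. So (\ref{mass})-(\ref{ener}) give
\begin{gather}
h_t=h^2+\big[\rho\theta+2\nu\mu zqh_z+2\nu\zeta(h+zqh_z)\big]_z+2\nu\mu h_z,
\qquad g_t=-2zh_z,\label{Lh}\\
\frac{\theta_t}{a}=2\theta(h+zqh_z)
+4\nu A_z\big[\mu(zqh_z)^2+\zeta(h+zqh_z)^2\big]
+2\nu(zq\kappa\theta_z)_z .\label{Lth}
\end{gather}

\begin{lem}\label{Lcold}
$\theta(t,0)=\theta_z(t,0)=0$ for all $t\in[0,T^*)$.
\end{lem}
\begin{proof}
Both quantities vanish at $t=0$ by (\ref{data1}). By (\ref{coef2}), the right
side of (\ref{Lth}) at $z=0$ is $O(|\theta(t,0)|)$, locally uniformly in $t$. So
$\theta(t,0)=0$. Given this, the $z$-derivative of the right side at $z=0$ is
$O(|\theta_z(t,0)|)$, and Gronwall's inequality applies again.
\end{proof}

Now let
$$
H(t)=h(t,0),\qquad \ell(t)=-\frac{h(t,0)}{h_z(t,0)},\qquad
\ve(t)=\frac{\nu}{H\ell}.
$$
By (\ref{data2}), $H(0)=1/T_0$ and $\ell(0)$ are positive and independent of
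$\nu$. Hence $\ve_0:=\ve(0)$ is a fixed multiple of $\nu$. As long as $H>0$ and
$h_z(t,0)<0$, we introduce
$$
s=\int_0^tH\,dt',\qquad y=\frac z\ell,\qquad w=\frac hH,\qquad
B=\frac{HA}{\ell},\qquad \eta=\frac{\theta}{\nu B},
$$
and we write
$$
\alpha=\frac{H_s}{H},\qquad \beta=-\frac{\ell_s}{\ell},\qquad
D=\partial_s+\beta y\partial_y=H^{-1}\partial_t,\qquad \omega=1+y .
$$
A prime on a function of $y$ means $\partial_y$. By Lemma \ref{Lcold}, $\eta$ is
smooth, and
\begin{equation}\label{norm}
w(s,0)=1,\quad w'(s,0)=-1,\quad g(s,0)=1,\quad \eta(s,0)=0,\quad\eta\geq0 .
\end{equation}
The initial values of $w,g,B,\eta$ do not depend on $\nu$. We have
\begin{equation}\label{EB}
yB'=gB,\qquad D\log B=\alpha+\beta-2w,\qquad \rho\theta=\nu Hyq\eta .
\end{equation}
Write $\mu=1+\theta\hat\mu$, $\zeta=\theta\hat\zeta$ and
$\kappa=\theta\hat\kappa$, where $\hat\mu,\hat\zeta,\hat\kappa$ are smooth
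functions of $\theta$. Put
$$
d=w+yqw',\qquad Q=\eta+yq\eta' .
$$
Since $yq\theta'=\nu BQ$, the equations (\ref{Lh})-(\ref{Lth}) become
\begin{gather}
Dw+\alpha w=w^2+\ve\mathcal V,\label{Ew}\\
Dg=-2yw',\label{Eg}\\
D\eta+(\alpha+\beta)\eta=\mathcal G+\nu\mathcal H+\ve\mathcal K,\label{Eeta}
\end{gather}
where
\begin{align*}
\mathcal V&=\big[yq\eta+2(\mu+\zeta)yqw'+2\zeta w\big]'+2\mu w',&
\mathcal G&=2(w+ad)\eta+4ayq(w')^2,\\
\mathcal H&=4a\eta\big[\hat\mu Byq(w')^2+\hat\zeta B'd^2\big],&
\mathcal K&=2a\big[(\kappa Q)'+\nu\hat\kappa B'\eta Q\big].
\end{align*}

Let $m(s)=\mathcal V'(s,0)$. From (\ref{norm}) and $\theta=\nu B\eta=O(y^2)$ we
obtain $\mathcal V(s,0)=-4$ and
\begin{equation}\label{m}
m=\big[6w''+4g'+(2+4\nu\hat\zeta B')\eta'\big]_{y=0}.
\end{equation}
The last term is nonnegative. Evaluating (\ref{Ew}) and its derivative at $y=0$,
and using $\ve_s=(\beta-\alpha)\ve$, we find the exact laws
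\begin{equation}\label{mod}
\alpha=1-4\ve,\qquad \beta=1+(4-m)\ve,\qquad \ve_s=-(m-8)\ve^2 .
\end{equation}

We shall compare the solution with the free motion of the particles. Let
$w_0,g_0$ be the initial values of $w,g$. With $\tau=e^{-s}$, define
$$
J=1-(1-\tau)w_0(\tau y),\qquad \bw=\frac{\tau w_0(\tau y)}{J},\qquad
\bg=g_0(\tau y)+\frac{2yJ'}{J}.
$$

\begin{lem}\label{Lfree}
The pair $(\bw,\bg)$ solves (\ref{Ew})-(\ref{Eg}) with $\ve=0$ and
$\alpha=\beta=1$, and it equals $(w_0,g_0)$ at $s=0$. For all $s,y\geq0$ and
$j\geq0$,
\begin{equation}\label{free1}
|\partial_y^j\bw|\leq C_j\omega^{-1-j},\qquad C^{-1}\leq\bg\leq C,\qquad
|\bg'|\leq C .
\end{equation}
At $y=0$ we have
\begin{equation}\label{free2}
\bw=1,\qquad \bw'=-1,\qquad \bw''=2+\tau(w_0''(0)-2).
\end{equation}
Finally, $\bw\to\omega^{-1}$ in $C^1_{loc}([0,\infty))$ as $s\to\infty$.
\end{lem}
\begin{proof}
Let $r$ be the radius at which the initial value of the variable $y$ equals
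$\tau y$. Then $r^2\asymp\tau y$ and $w_0(\tau y)=-T_0v_0(r)/r$. By
(\ref{data2}), $1+T_0v_0'(r)\asymp\min(r^2,1)$, and the same holds for its mean
value $1+T_0v_0(r)/r$. Therefore
$$
J\asymp\min(\tau\omega,1),\qquad 1+(1-\tau)T_0v_0'(r)\asymp\min(\tau\omega,1).
$$
Since $2y\partial_y=g_0(\tau y)\,r\partial_r$, we get
$$
\bg=g_0(\tau y)\,\frac{1+(1-\tau)T_0v_0'(r)}{J}\asymp1 .
$$
The function $w_0$ is Schwartz, and
$\frac{\tau}{1+\tau y}\leq\omega^{-1}\min(\tau\omega,1)$. Hence
$$
|\partial_y^jJ|\leq C_j\omega^{-j}J,\qquad
|\partial_y^j(\tau w_0(\tau y))|\leq C_j\omega^{-1-j}J,
$$
which gives the other bounds in (\ref{free1}). The equations follow from
$(\partial_s+y\partial_y)\log J=-\bw$. The remaining statements follow from
$1/\bw=1+\tau^{-1}(1/w_0(\tau y)-1)$ for small $\tau y$.
\end{proof}

The difference $\tw=w-\bw$ vanishes at $s=0$ and satisfies
\begin{equation}\label{Etw}
D\tw+\alpha\tw=(w+\bw)\tw+\ve\mathcal F,\qquad
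\mathcal F=\mathcal V+4\bw+(m-4)y\bw' .
\end{equation}
By (\ref{free2}), $\mathcal F(s,0)=\mathcal F'(s,0)=0$.

\section{\textit{A priori} estimates for the rescaled problem}\label{S3}

In this section $f_j=\partial_y^jf$ for $f=w,\bw,\tw,g,q,\eta$ and $j\geq1$, and
$\int$ means $\int_0^\infty dy$. For $j\geq0$ and $n\in\mathbb R$, let
$$
\|f\|_{j,n}^2=\sum_{i\leq j}\int\omega^{2(n+i)-1}|\partial_y^if|^2 .
$$
This is equivalent to the $H^j(0,\infty)$ norm of $\omega^nf$ in the variable
$\log\omega$. So the usual Sobolev, product and interpolation inequalities give,
for $j\geq1$,
\begin{gather}
\sum_{i<j}\omega^{n+i}|\partial_y^if|\leq C_j\|f\|_{j,n},\qquad
\|f\tilde f\|_{j,n+\tilde n}\leq C_j\|f\|_{j,n}\|\tilde f\|_{j,\tilde n},
\label{sob}\\
\|f\|_{j-1,n}\leq C_j\|f\|_{0,n}^{\frac1j}\|f\|_{j,n}^{1-\frac1j},\qquad
\|f\|_{j,n}\leq C_j\big(\|f\|_{0,n}+\|\partial_y^jf\|_{0,n+j}\big).\label{interp}
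\end{gather}
Suppose that $\Phi$ is smooth on a compact interval containing the range of $f$.
Moser's estimate \cite{Tay}, applied on unit intervals of $\log\omega$ and
summed, gives
\begin{equation}\label{moser}
\|\Phi(f)\|_{j,n}\leq C_{j,\Phi}(1+\|f\|_{j,n})\qquad\textrm{for }n<0 .
\end{equation}

We fix $\delta=\frac1{200}$. For an integer $k\geq6$, let
$$
N(s)=\ve^{-1}\|\tw\|_{k,1-\delta}^2+\|g\|_{k,-\delta}^2+\|\eta\|_{k,2-\delta}^2 .
$$

\begin{lem}\label{Lmain}
There exist $k$, $M$ and $\nu_0>0$ with the following property. If $\nu\leq\nu_0$
and
\begin{equation}\label{boot}
N\leq M,\qquad \ve\leq2\ve_0,\qquad \theta\leq1
\end{equation}
on an interval $0\leq s\leq S$, then $N\leq\frac M2$, $\ve\leq\frac32\ve_0$ and
$\theta\leq\frac12$ there. These stronger inequalities hold at $s=0$.
\end{lem}

The rest of the section proves this lemma. We denote by $C$ constants which
depend only on $\gamma$, the functions $\mu,\lambda,\kappa$ and the triple
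$(\rho_0,u_0,\theta_0)$. The constants $C_k$ may depend also on $k$, and $C_M$ on
$k$ and $M$. None of them depends on $\nu$ or $S$. We choose $k$ first, then $M$,
and finally $\nu_0$. Since $\ve\leq C\nu$, any product of $C_M$ and a positive
power of $\nu$ or $\ve$ may be assumed as small as we wish.

\medskip
\textbf{I. Estimates for the density and the coefficients.}

By (\ref{free1}), (\ref{sob}) and (\ref{boot}),
\begin{equation}\label{wlow}
|w|+\omega|w'|\leq C\omega^{-1+\delta},\qquad \|w\|_{k,1-\delta}\leq C_k .
\end{equation}
Let $F=B/y$, so that $D\log F=\alpha-2w$. At $y=0$ this gives
\begin{equation}\label{F0}
B'(s,0)=F(s,0)\leq Ce^{-s}.
\end{equation}
Hence $|m|\leq C_M$, and (\ref{mod}) yields
\begin{equation}\label{modest}
|\alpha-1|+|\beta-1|+|\ve_s/\ve|\leq C_M\ve .
\end{equation}

From (\ref{Eg}) we have $\partial_sg'(s,0)=2-\beta g'(s,0)$. Together with
(\ref{free2}), this shows that there is $s_1\leq C$ such that $g'(s,0)\geq1$ and
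$w''(s,0)\geq\frac32$ for $s\geq s_1$. For these $s$, (\ref{m}) gives $m\geq13$.
Using (\ref{modest}) on $[0,s_1]$, we conclude that
\begin{equation}\label{eps}
\ve\leq\tfrac32\ve_0\ \textrm{ on }[0,S],\qquad
\ve_s\leq-5\ve^2\ \textrm{ for }s\geq s_1 .
\end{equation}

The characteristics of $D$ are the particle paths. They satisfy $dy/ds=\beta y$
with $\beta\geq\frac12$. So along each of them,
\begin{equation}\label{chi}
\int_0^S\chi(y(s))\,ds\leq8,\qquad\textrm{where }
\chi(y)=\min(y^{\frac12},y^{-\frac12}).
\end{equation}

Next we bound $g$. Let $Y\geq1$. We have
$$
|D(g-\bg)|=|-2y\tw'+(1-\beta)y\bg'|\leq C_M\nu^{\frac12}y,
$$
and so $|g-\bg|\leq C_M\nu^{\frac12}Y$ for $y\leq Y$. For $y\geq Y$, (\ref{wlow})
gives $|Dg|\leq Cy^{-\frac12}$. Thus $g$ varies by at most $CY^{-\frac12}$ on the
part of a characteristic which lies in $y\geq Y$. That part begins either at
$y=Y$ or at $s=0$. Choosing $Y$ large and then $\nu_0$ small, we obtain from
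(\ref{free1}) that
\begin{equation}\label{glow}
C^{-1}\leq g\leq C .
\end{equation}
Since $w(s,0)=1$, (\ref{wlow}) gives
$$
D\log(F\omega^{-1-\delta})\leq\omega^{-1}-2w\leq C\chi,\qquad
D\log(A/z)=-2w\leq C\chi .
$$
Using (\ref{chi}) and $1/\rho=gA/z$, we deduce
\begin{equation}\label{Flow}
F\leq C\omega^{1+\delta},\qquad \rho\geq C^{-1}.
\end{equation}

For derivatives we use the following identity, which comes from one integration
by parts. If $Df+cf=\mathcal P$ with $c=c(s)$, then
\begin{equation}\label{ident}
\begin{split}
\frac12\frac{d}{ds}\int|\partial_y^jf|^2\omega^{2(j+n)-1}
&+\int\Big(c-\beta n+\frac{\beta(j+n-\frac12)}{\omega}\Big)
|\partial_y^jf|^2\omega^{2(j+n)-1}\\
&=\int\partial_y^j\mathcal P\,\partial_y^jf\,\omega^{2(j+n)-1}.
\end{split}
\end{equation}
We apply it to (\ref{Eg}) with $c=0$, $n=-\delta$ and $1\leq j\leq k-1$. The
bracket is at least $\delta/2$, and $\|yw'\|_{k-1,-\delta}\leq C_k$. With
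(\ref{glow}) and (\ref{moser}), we get
\begin{equation}\label{gmid}
\|g\|_{k-1,-\delta}+\|q\|_{k-1,-\delta}\leq C_k .
\end{equation}

We have $\omega(\log F)'=\omega(g-1)/y$. This function is bounded by $C_M$, and
so is its norm $\|\cdot\|_{k-1,-\delta}$. Near $y=0$ this follows from
$(g-1)/y=\int_0^1g'(\xi y)d\xi$. In particular $\log F$ has bounded oscillation
on unit intervals of $\log\omega$. Moser's estimate on these intervals and
(\ref{Flow}) give $\|F\|_{k,-1-2\delta}\leq C_M$. Since $B=yF$, $B'=gF$ and
$\theta=\nu B\eta\in[0,1]$, we obtain from (\ref{sob}) and (\ref{moser}) that
\begin{equation}\label{basic}
\|f\|_{k,n-3\delta}\leq C_M
\end{equation}
for each of the following \emph{basic functions} $f$, of \emph{degree} $n$:
$$
\begin{array}{c|ccccc}
f&B&y,\ B'&g,\ q,\ \Phi(\theta)&w&\eta\\ \hline
n&-2&-1&0&1&2
\end{array}
$$
Here $\Phi$ is any fixed smooth function.

Let each derivative raise the degree by one, and let degrees add in products. We
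expand $\mathcal V$ and $\mathcal K$ by means of $q'=-q^2g'$ and
$\Phi(\theta)'=\nu\Phi_\theta(\theta)(B'\eta+B\eta')$. Then $\mathcal V$ is a sum
of monomials of degree $2$, and $\mathcal G,\mathcal H,\mathcal K$ are sums of
monomials of degree $3$. Each monomial has at most ten basic factors, which carry
at most two derivatives in total. Since $30\delta<\frac14$, (\ref{sob}) and
(\ref{basic}) give
\begin{equation}\label{point}
|\partial_y^j\mathcal V|
+\omega\big(|\partial_y^j\mathcal H|+|\partial_y^j\mathcal K|\big)
\leq C_M\omega^{-\frac74-j},\qquad j=0,1,2 .
\end{equation}
Now differentiate a monomial of degree $n$ exactly $k$ times. Call a resulting
term $\mathcal R$ a \emph{remainder} if no basic factor in it carries more than
$k$ derivatives. At most one factor then carries exactly $k$ derivatives, and the
others can be estimated pointwise. Hence
\begin{equation}\label{rem}
\|\mathcal R\|_{0,k+n-\frac14}\leq C_M .
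\end{equation}

\medskip
\textbf{II. Estimates for the temperature and the velocity.}

Let $\sigma=\frac12\min(3-2\gamma,\frac\delta2)>0$. Suppose that
$Df=cf+\mathcal P$ for $y>0$, where $c(s,y)\leq-\sigma+C\chi(y)$. Integrating
along characteristics and using (\ref{chi}), we have
\begin{equation}\label{duh}
\|f(s)\|_{L^\infty}\leq Ce^{-\sigma s}\|f(0)\|_{L^\infty}
+C\int_0^se^{-\sigma(s-s')}\|\mathcal P(s')\|_{L^\infty}ds' .
\end{equation}

Let $\phi=y\omega^{-3+\frac\delta2}$. By (\ref{Eeta}), $f=\eta/\phi$ satisfies
such an equation with
$$
c=2(w+ad)-\alpha-\beta-\beta\frac{y\phi'}{\phi},\qquad
\mathcal P=\frac{4ayq(w')^2+\nu\mathcal H+\ve\mathcal K}{\phi}.
$$
By (\ref{wlow}), (\ref{modest}) and (\ref{glow}),
$$
c\leq2\gamma-3+Cy+C_M\nu\quad(y\leq1),\qquad
c\leq-\tfrac\delta2+Cy^{-\frac12}+C_M\nu\quad(y\geq1).
$$
Since $\gamma<\frac32$, this gives $c\leq-\sigma+C\chi$. The functions
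$\mathcal H$ and $\mathcal K$ vanish at $y=0$, so (\ref{point}) yields
$|\mathcal P|\leq C+C_M\nu$. From (\ref{duh}) we conclude that
\begin{equation}\label{etalow}
0\leq\eta\leq Cy\omega^{-3+\frac\delta2},\qquad \|\eta\|_{0,2-\delta}\leq C .
\end{equation}

In particular $B\eta\leq C$ for $y\leq1$. For $y\geq1$ we use (\ref{EB}),
(\ref{Eeta}), (\ref{Flow}) and (\ref{point}) to get
$$
D(B\eta)=2ad\,B\eta+B\big(4ayq(w')^2+\nu\mathcal H+\ve\mathcal K\big)
\leq C\chi\,(B\eta+1).
$$
Since $B\eta$ is bounded at $s=0$, it follows from (\ref{chi}) that
\begin{equation}\label{thlow}
0\leq\theta=\nu B\eta\leq C\nu .
\end{equation}

Similarly, by (\ref{Etw}), $f=\tw/(y\phi)$ satisfies
$Df=cf+\ve\mathcal F/(y\phi)$ with
$$
c=w+\bw-\alpha-\beta-\beta\frac{y\phi'}{\phi}.
$$
Here $c\leq-1+Cy+C_M\nu$ for $y\leq1$, and the bound for $y\geq1$ is the same as
before. Since $\mathcal F$ vanishes to second order at $y=0$, (\ref{free1}) and
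(\ref{point}) give $|\mathcal F|\leq C_My\phi$. By (\ref{modest}),
$\ve(s')\leq e^{\frac\sigma2(s-s')}\ve(s)$ for $s'\leq s$. So (\ref{duh}) gives
$|\tw|\leq C_M\ve y\phi$. With (\ref{interp}) and (\ref{boot}), we obtain
\begin{equation}\label{twlow}
\|\tw\|_{0,1-\delta}\leq C_M\ve,\qquad
\|\tw\|_{k-1,1-\delta}\leq C_M\ve^{\frac12+\frac1{2k}} .
\end{equation}

The radial velocity $v=-rh$ satisfies $Dv=-rH\ve\mathcal V$, and
$(rH\ve)^2=2\nu\ve B$. By (\ref{Flow}) and (\ref{point}), $|Dv|\leq C_M\nu\chi$.
Thus
\begin{equation}\label{ulow}
|u|\leq\|u_0\|_{L^\infty}+C_M\nu .
\end{equation}

\medskip
\textbf{III. Estimates for the highest derivatives.}

Let $W=\omega^{2k+1-2\delta}$ and $\|f\|_W^2=\int f^2W$. We define
$$
\mathcal E=\big(\ve^{-1}\tw_k^2+\omega^{-2}g_k^2+\omega^2\eta_k^2\big)W,\qquad
E=\int\mathcal E,\qquad \mathcal D=\int y\,\tw_{k+1}^2W .
$$
We apply (\ref{ident}) with $j=k$ to (\ref{Etw}), (\ref{Eg}) and (\ref{Eeta}),
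taking $n=1-\delta$, $-\delta$ and $2-\delta$, respectively. In all three cases
$|c-\beta n-\delta|\leq C_M\ve$. We multiply the first identity by $\ve^{-1}$,
use (\ref{modest}), and add. This gives
\begin{equation}\label{top}
\frac12\frac{dE}{ds}+\int\Big(\frac\delta2+\frac{k}{2\omega}\Big)\mathcal E
\leq\sum_{j=1}^5I_j,
\end{equation}
where
\begin{gather*}
I_1=\int\tw_kW\,\partial_y^k\big[\ve^{-1}(w+\bw)\tw+4\bw+(m-4)y\bw'\big],\qquad
I_2=\int\tw_kW\,\partial_y^k\mathcal V,\\
I_3=-2\int\omega^{-2}g_kW\,\partial_y^k(yw'),\qquad
I_4=\int\omega^2\eta_kW\,\partial_y^k(\mathcal G+\nu\mathcal H),\\
I_5=\ve\int\omega^2\eta_kW\,\partial_y^k\mathcal K .
\end{gather*}
The terms which lose a derivative will all be bounded by a multiple of
$$
X=\int y|\tw_{k+1}|\big(\omega^{\frac14}|\eta_k|+\omega^{-\frac74}|g_k|\big)W .
$$
By the Cauchy-Schwarz inequality,
\begin{equation}\label{X}
X\leq2\mathcal D^{\frac12}\Big(\int\omega^{-\frac12}\mathcal E\Big)^{\frac12}.
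\end{equation}
It is important that the constants in front of $X$ and
$\int\omega^{-\frac12}\mathcal E$ do not depend on $k$ or $M$. We shall often use
$\|\tw_k\|_W\leq C_M\ve^{\frac12}$.

\textit{Estimate of $I_1$.} By Leibniz' rule, (\ref{sob}) and (\ref{wlow}),
$$
\big\|\partial_y^k[(w+\bw)\tw]-(w+\bw)\tw_k\big\|_W\leq C_k\|\tw\|_{k-1,1-\delta}.
$$
Hence (\ref{free1}) and (\ref{twlow}) give
$$
I_1\leq C\int\omega^{-\frac12}\mathcal E+C_M\ve^{\frac1{2k}} .
$$

\textit{Estimate of $I_2$.} We collect the terms of $\partial_y^k\mathcal V$
which contain $w_{k+2}$, $w_{k+1}$, $\eta_{k+1}$ or $g_{k+1}$. This gives
$$
\partial_y^k\mathcal V=\big[y(a_0\tw_{k+1}+a_1\eta_k+a_2g_k)\big]'
+b_1\tw_{k+1}+\mathcal R_1,
$$
with
\begin{gather*}
a_0=2(\mu+\zeta)q,\qquad
a_1=q+2\nu F\big[(\mu+\zeta)_\theta\,yqw'+\zeta_\theta w\big],\\
a_2=-q^2\big[\eta+2(\mu+\zeta)w'\big],\qquad b_1=2(\mu+\zeta)+k(ya_0)' .
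\end{gather*}
Here $\mathcal R_1$ consists of remainders and of
$(ya_0\bw_{k+1})'+b_1\bw_{k+1}$. By (\ref{rem}) and (\ref{free1}),
$\|\mathcal R_1\|_W\leq C_M$. By (\ref{wlow}), (\ref{glow}), (\ref{Flow}) and
(\ref{etalow}), there is $c_0>0$, independent of $k$ and $M$, such that
$$
2c_0\leq a_0\leq C,\qquad |a_1|\leq C\omega^{\frac14},\qquad
|a_2|\leq C\omega^{-\frac74}.
$$
Also $|b_1|+\omega|b_1'|\leq C_M\omega^{\frac14}$ and $|W'|\leq C_kW/\omega$.
Since $b_1(s,0)=2+2k>0$, the boundary term at $y=0$ has the good sign:
$$
\int b_1\tw_{k+1}\tw_kW=-(1+k)\tw_k(s,0)^2-\frac12\int(b_1W)'\tw_k^2\leq C_M\ve .
$$
After an integration by parts, the first term of $\partial_y^k\mathcal V$
contributes
\begin{align*}
&-\int y(a_0\tw_{k+1}+a_1\eta_k+a_2g_k)(\tw_{k+1}W+\tw_kW')\\
&\qquad\leq-2c_0\mathcal D+CX+C_M\ve^{\frac12}(1+\mathcal D^{\frac12}).
\end{align*}
Therefore
$$
I_2\leq-c_0\mathcal D+CX+C_M\ve^{\frac12}.
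$$

\textit{Estimate of $I_3$.} Since
$\partial_y^k(yw')=y\tw_{k+1}+y\bw_{k+1}+kw_k$, we have
$$
I_3\leq2X+C_kE^{\frac12}.
$$

\textit{Estimate of $I_4$.} We write
$$
\partial_y^k(\mathcal G+\nu\mathcal H)
=ya_3\tw_{k+1}+a_4\eta_k+a_5g_k+\mathcal R_2,
$$
with
\begin{gather*}
a_3=2aq(\eta+4w')+8a\nu q\eta(\hat\mu Bw'+\hat\zeta B'd),\\
a_4=2(w+ad),\qquad a_5=-2ayq^2w'(\eta+2w').
\end{gather*}
The same pointwise bounds as above give
$$
|a_3|\leq C\omega^{-\frac74},\qquad |a_4|\leq C\omega^{-\frac12},\qquad
|a_5|\leq C\omega^{-\frac52}.
$$
The function $\mathcal R_2$ has three parts. The first is $ya_3\bw_{k+1}$. The
second is $\nu$ times a sum of remainders of $\partial_y^k\mathcal H$. The third
consists of terms of $\partial_y^k\mathcal G$ in which $w$ carries at most $k$
derivatives and $g,q,\eta$ carry at most $k-1$. These terms contain at most one
factor $\eta$. So (\ref{wlow}), (\ref{gmid}) and (\ref{rem}) give
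$$
\|\omega\mathcal R_2\|_W\leq C_k\big(1+\|\eta\|_{k-1,2-\delta}\big)+C_M\nu
\leq C_k(1+E)^{\frac12-\frac1{2k}} .
$$
In the last step we used (\ref{interp}) and (\ref{etalow}). Hence
$$
I_4\leq CX+C\int\omega^{-\frac12}\mathcal E+C_k(1+E)^{1-\frac1{2k}} .
$$

\textit{Estimate of $I_5$.} As for $\mathcal V$, we have
$$
\frac{\partial_y^k\mathcal K}{2a}
=\big[\kappa yq(\eta_{k+1}-q\eta'g_k)\big]'+b_2\eta_{k+1}+\mathcal R_3,\qquad
b_2=2\kappa+k(\kappa yq)'+\nu\kappa_\theta BQ .
$$
Here $\|\omega\mathcal R_3\|_W\leq C_M$, $b_2(s,0)=0$ and
$|b_2|+\omega|b_2'|\leq C_M\omega^{\frac14}$. We integrate the first two terms by
parts. Since $0\leq\kappa\leq C$, Young's inequality gives
\begin{align*}
\frac{I_5}{2a\ve}&\leq-\int\kappa yq\,\eta_{k+1}^2\omega^2W
+C_M\int\kappa yq|\eta_{k+1}|
\big(\omega^{-\frac52}|g_k|+\omega^{-1}|\eta_k|\big)\omega^2W+C_M\\
&\leq C_M .
\end{align*}
No lower bound on $\kappa$ is used here.

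\medskip
\textbf{IV. Conclusion.}

We insert these five estimates into (\ref{top}), and use (\ref{X}) and Young's
inequality to absorb $\mathcal D$. This gives
$$
\frac12\frac{dE}{ds}+\int\Big(\frac\delta2+\frac k{2\omega}\Big)\mathcal E
\leq C_*\int\omega^{-\frac12}\mathcal E+C_k(1+E)^{1-\frac1{2k}}
+C_M\ve^{\frac1{2k}},
$$
where $C_*$ does not depend on $k$ or $M$. We now fix
$k\geq\max(6,2C_*^2/\delta)$, so that
$C_*\omega^{-\frac12}\leq\frac\delta4+\frac k{2\omega}$. If $\nu_0$ is so small
that the last term is at most $1$, then
$$
\frac{dE}{ds}+\frac\delta2E\leq C_k(1+E)^{1-\frac1{2k}} .
$$
Since $\tw=0$ at $s=0$, we have $E(0)\leq N(0)\leq C_k$. Hence $E\leq C_k$ on
$[0,S]$. By (\ref{interp}), (\ref{glow}), (\ref{etalow}) and (\ref{twlow}), it
follows that $N\leq C_k$ on $[0,S]$, with a constant independent of $M$. We take
$M$ to be twice this constant, and then $\nu_0$ so small that all the preceding
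requirements are met. In view of (\ref{eps}) and (\ref{thlow}), Lemma
\ref{Lmain} is proved.

\section{Existence result for degenerate conductivity}\label{S4}

\begin{lem}\label{Lloc}
Assume (\ref{coef1}). Suppose that the initial values satisfy
$(\rho-1,u,\theta)\in\mathcal S$, $\rho>0$ and $\theta\geq0$. Then
(\ref{mass})-(\ref{far}) has a unique maximal smooth solution. If $T^*<\infty$,
then
$$
\Lambda(t)=\|(\rho,\rho^{-1},u,\theta)(t)\|_{W^{2,\infty}}
$$
is unbounded on $[0,T^*)$.
\end{lem}

\begin{proof}
Let $K=a\nu\kappa/\rho\geq0$. The temperature equation reads
$$
\theta_t+u\cdot\nabla\theta-K\Delta\theta
=a\nu\rho^{-1}\big(\kappa_\theta|\nabla\theta|^2+\mathbb S:\nabla u\big)
-a\theta\,\dv u .
$$
We begin with a linear estimate. Suppose that $Z=(Z_1,Z_2,Z_3)$ satisfies
\begin{equation}\label{lin}
\begin{split}
&\partial_tZ_1+U_1\cdot\nabla Z_1=G_1,\\
&\partial_tZ_2-\nu\rho^{-1}(\mu\Delta Z_2+\zeta\nabla\dv Z_2)=\dv G_0+G_2,\\
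&\partial_tZ_3+U_2\cdot\nabla Z_3-K\Delta Z_3=G_3 .
\end{split}
\end{equation}
Assume that $U_1,U_2$ are bounded in $W^{1,\infty}$, and that
$\sum\|G_i\|_{L^2}\leq C(\Gamma+\|\nabla Z_2\|_{L^2})$ for some
$\Gamma\geq\|Z\|_{L^2}$. We multiply by $Z$ and integrate. The second equation
provides a positive multiple of $\|\nabla Z_2\|_{L^2}^2$, which absorbs every
occurrence of $\nabla Z_2$ on the right. In the third equation we use
$\int KZ_3\Delta Z_3\,dx\leq\frac12\int\Delta K\,Z_3^2dx$. We obtain
\begin{equation}\label{linest}
\frac d{dt}\|Z\|_{L^2}^2\leq C\Gamma^2,
\end{equation}
where $C$ depends on $\Lambda$ and on the assumed bounds.

Let $V=(\rho-1,u,\theta)$. For each $j\geq0$, the function $Z=\Delta^jV$
satisfies (\ref{lin}) with $\Gamma=C\|V\|_{H^{2j}}$, and with constants depending
on the solution only through $\Lambda$. This follows from the Gagliardo-Nirenberg
and Moser inequalities once the derivatives of order $2j+1$ are accounted for.
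Those of $u$ are bounded by $\|\nabla Z_2\|_{L^2}$. Those of $\rho$ and $\theta$
in the momentum equation have Lipschitz coefficients, and we put them into
$\dv G_0$. Those of $\rho$ and $\theta$ in their own equations are transport
terms, because
$$
\big\|\Delta^j(K\Delta\theta)-K\Delta^{j+1}\theta
-2j\nabla K\cdot\nabla\Delta^j\theta\big\|_{L^2}
\leq C(j,\Lambda)\|V\|_{H^{2j}} .
$$
Thus (\ref{linest}) gives
\begin{equation}\label{tame}
\frac d{dt}\big(\|V\|_{L^2}^2+\|\Delta^jV\|_{L^2}^2\big)
\leq C(j,\Lambda)\|V\|_{H^{2j}}^2 .
\end{equation}

To construct a solution, we write the system in nonconservative form. We add
$\iota\Delta\rho$ and $\iota\Delta\theta$, $\iota>0$, to the right sides of the
equations for $\rho$ and $\theta$. The result is a quasilinear strongly parabolic
system. It has a local solution in $\bigcap_jH^j$, which continues while its
$H^4$ norm and $1/\rho$ stay bounded \cite{Tay}. Since
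$\mathbb S:\nabla u\geq0$, the maximum principle gives $\theta\geq0$. It also
gives $\rho\geq\inf\rho(0,\cdot)\exp(-\int_0^t\|\dv u\|_{L^\infty}dt')$. The
added terms have the good sign in (\ref{tame}). As
$H^4\hookrightarrow W^{2,\infty}$, all Sobolev norms are bounded on a time
interval independent of $\iota$. Letting $\iota\to0$ along a subsequence, we
obtain a solution.

The difference of two solutions satisfies (\ref{lin}) with $\Gamma=\|Z\|_{L^2}$,
which proves uniqueness. The same is true of
$Z=(1+|x|^2)^n(1+\iota|x|^2)^{-n}V$ for every $n$, uniformly in $\iota\in(0,1)$.
Hence $V$ has all moments in $L^2$. By interpolation and the equations,
$V\in C^1([0,T^*);\mathcal S)$. Finally, if $\Lambda$ is bounded on a finite
interval $[0,T^*)$, these estimates bound $V$ in $\mathcal S$, and the solution
extends beyond $T^*$.
\end{proof}

\section{Blow-up}\label{S5}

\textbf{Proof of Theorem \ref{T1}}

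Let $k$, $M$ and $\nu_0$ be given by Lemma \ref{Lmain}. Let $[0,T_1)$ be the
largest subinterval of $[0,T^*)$ on which $H>0$ and $h_z(t,0)<0$, and let
$[0,S_1)$ be the corresponding range of $s$. The quantities in (\ref{boot}) are
continuous in $s$. So, by Lemma \ref{Lmain}, all the estimates of Section
\ref{S3} hold on $[0,S_1)$.

We claim that $S_1=\infty$. Suppose not. By (\ref{modest}), $H$ and $\ell$ stay
between positive constants. Hence $T_1<\infty$, and necessarily $T_1=T^*$. Since
$|D\log(A/z)|\leq C$, the functions $A/z$ and $\rho$ also stay between positive
constants. From $(\log\rho)'=-(g-1)/y-g'/g$ and (\ref{basic}) we have
$$
|\partial_y^j\log\rho|+|\partial_y^j\theta|+\omega|\partial_y^jw|
\leq C_M\omega^{\frac14-j},\qquad j=1,2 .
$$
For a radial function $f$ we have $\nabla f=\ell^{-1}\rho f'x$, and here
$|x|^2\asymp y$. It follows that $\Lambda$ is bounded on $[0,T^*)$. This
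contradicts Lemma \ref{Lloc}, and the claim is proved.

By (\ref{mod}),
\begin{equation}\label{H}
\frac d{dt}\frac1H=-1+4\ve .
\end{equation}
Since $0<\ve\leq C\nu$ and $H\to\infty$ as $s\to\infty$, we get
$T_0\leq T_1\leq T_0+C\nu$. At the origin $\dv u=-2H$, so
\begin{equation}\label{rho0}
\rho(t,0)=\rho_0(0)e^{2s}\to\infty\qquad\textrm{as }t\nearrow T_1 .
\end{equation}
Therefore $T^*=T_1$. The bounds (\ref{bounds}) are (\ref{Flow}), (\ref{ulow}) and
(\ref{thlow}).

The data entered the proof only through finitely many Schwartz seminorms, and
through positive lower bounds for
$$
\rho_0,\qquad -v_0'(0),\qquad \inf_{r>0}\frac{v_0'(r)-v_0'(0)}{\min(r^2,1)} .
$$
Since $v_0'$ extends to a smooth even function, such bounds persist under small
radial perturbations. This gives the stability and completes the proof of Theorem
\ref{T1}.

\medskip
\textbf{Proof of Theorem \ref{T2}}

All limits are taken as $s\to\infty$. By (\ref{eps}), $\ve\to0$. Hence
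$\alpha,\beta\to1$ and $\|\tw\|_{k,1-\delta}\to0$. By Lemma \ref{Lfree},
\begin{equation}\label{wlim}
w\to\frac1{1+y}\ \textrm{ in }C^1_{loc}([0,\infty)),\qquad w''(s,0)\to2 .
\end{equation}

Let $\psi=\frac{g-1}{y}-\frac2{1+y}$. From (\ref{Eg}),
$$
D\psi+\beta\psi=-2w'-\frac{2\beta}{(1+y)^2},
$$
and the right side tends to zero locally uniformly. Backward characteristics move
toward $y=0$, so $\psi\to0$ locally uniformly as well. Since $(\log F)'=(g-1)/y$,
we obtain
\begin{equation}\label{glim}
g\to\frac{1+3y}{1+y},\qquad \frac{F(s,y)}{F(s,0)}\to(1+y)^2,\qquad g'(s,0)\to2 .
\end{equation}

Let $P(s)=\eta'(s,0)$, which is bounded. We differentiate (\ref{Eeta}) at $y=0$,
and use (\ref{norm}), (\ref{F0}) and (\ref{point}). This gives
\begin{equation}\label{etajet}
\frac{dP}{ds}+(3-2\gamma)P=4(\gamma-1)+o(1).
\end{equation}
So $P\to\frac{4(\gamma-1)}{3-2\gamma}$. By (\ref{m}) and (\ref{mod}),
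$$
\frac d{ds}\frac1\ve=m-8\to12+\frac{8(\gamma-1)}{3-2\gamma}=c_\gamma .
$$
Consequently
$$
\ve=\frac{1+o(1)}{c_\gamma s},\qquad
\log H=s-\Big(\frac4{c_\gamma}+o(1)\Big)\log s .
$$
By (\ref{H}), $(T^*-t)H\to1$, and hence $s/|\log(T^*-t)|\to1$. We have
$\nabla u(t,0)=-HI$, and (\ref{rho0}) gives
$\rho(t,0)=H^2s^{\frac8{c_\gamma}+o(1)}$. Since
$\frac8{c_\gamma}=\frac{6-4\gamma}{7-4\gamma}$, this proves (\ref{rate}).

Finally, $F=HA/z$ and $F(s,0)=H/\rho(t,0)$. Therefore
$$
|x|^2=\frac{2\ell}{\rho(t,0)}\,\frac{yF(s,y)}{F(s,0)},\qquad
\frac{\rho(t,x)}{\rho(t,0)}=\frac{F(s,0)}{F(s,y)g(s,y)},\qquad
\frac{u\cdot x}{|x|^2}=-Hw .
$$
Since $\ell=\nu/(\ve H)$, we have $2\ell/\rho(t,0)=(1+o(1))R(t)^2$. By
(\ref{glim}), the circle $|x|=R(t)(\xi+\xi^3)$ corresponds to $y=\xi^2+o(1)$. Now
(\ref{profile}) follows from (\ref{wlim}) and (\ref{glim}). This completes the
proof of Theorem \ref{T2}.

\begin{thebibliography}{99}

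\bibitem{BK} J. Bricmont, A. Kupiainen, Universality in blow-up for nonlinear
heat equations, Nonlinearity 7 (1994), 539--575.

\bibitem{BCG} T. Buckmaster, G. Cao-Labora, J. G\'omez-Serrano, Smooth imploding
solutions for 3D compressible fluids, arXiv:2208.09445.

\bibitem{CGSS} G. Cao-Labora, J. G\'omez-Serrano, J. Shi, G. Staffilani,
Non-radial implosion for compressible Euler and Navier-Stokes in $\mathbb T^3$
and $\mathbb R^3$, arXiv:2310.05325.

\bibitem{CSV} J. Chen, S. Shkoller, V. Vicol, Smooth and stable Euler implosions,
arXiv:2605.00808.

\bibitem{CJ} Y. Cho, B. J. Jin, Blow-up of viscous heat-conducting compressible
flows, J. Math. Anal. Appl. 320 (2006), 819--826.

\bibitem{CRS} S. Cicortas, I. Rodnianski, E. Sandine, Instability of self-similar
implosions for the compressible Euler equations, arXiv:2611.07762.

\bibitem{GH} Y. Gu, X. Huang, Implosion for the three-dimensional full
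compressible Navier-Stokes equations, arXiv:2612.07259.

\bibitem{GHJ} Y. Guo, M. Had\v zi\'c, J. Jang, Continued gravitational collapse
for Newtonian stars, Arch. Ration. Mech. Anal. 239 (2021), 431--552.

\bibitem{HNW} T. Y. Hou, V. T. Nguyen, Y. Wang, $L^2$-based stability of blowup
with log correction for semilinear heat equation, arXiv:2404.09410.

\bibitem{KS} A. V. Kazhikhov, V. V. Shelukhin, Unique global solution with
respect to time of initial-boundary value problems for one-dimensional equations
of a viscous gas, J. Appl. Math. Mech. 41 (1977), 273--282.

\bibitem{LS} Q. Lei, X. Song, Global existence and large-time behavior of strong
solutions to the two-dimensional full compressible Navier-Stokes equations with
degenerate heat conductivity and large initial data, arXiv:2611.33110.

\bibitem{LWX} H.-L. Li, Y. Wang, Z. Xin, Non-existence of classical solutions
with finite energy to the Cauchy problem of the compressible Navier-Stokes
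equations, Arch. Ration. Mech. Anal. 232 (2019), 557--590.

\bibitem{LX} Z. Luo, Z. Xin, Global well-posedness and blowup behavior of
classical solutions with large oscillations and vacuum to the two-dimensional
isentropic compressible Navier-Stokes equations, Commun. Math. Sci. 10 (2012).

\bibitem{MRRS} F. Merle, P. Rapha\"el, I. Rodnianski, J. Szeftel, On the
implosion of a compressible fluid I, II, Ann. of Math. 196 (2022), 567--778 and
779--889.

\bibitem{MZ} F. Merle, H. Zaag, Stability of the blow-up profile for equations of
the type $u_t=\Delta u+|u|^{p-1}u$, Duke Math. J. 86 (1997), 143--195.

\bibitem{PZ} R. Pan, W. Zhang, Compressible Navier-Stokes equations with
temperature dependent heat conductivity, Commun. Math. Sci. 13 (2015), 401--425.

\bibitem{SWWZ} F. Shao, S. Wang, D. Wei, Z. Zhang, Blow-up of the 3-D
compressible Navier-Stokes equations for monatomic gases, arXiv:2501.15701.

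\bibitem{Tay} M. E. Taylor, Partial Differential Equations III: Nonlinear
Equations, Springer, New York, 1996.

\bibitem{VK} V. A. Vaigant, A. V. Kazhikhov, On existence of global solutions to
the two-dimensional Navier-Stokes equations for a compressible viscous fluid,
Siberian Math. J. 36 (1995), 1108--1141.

\bibitem{Xin} Z. Xin, Blowup of smooth solutions to the compressible
Navier-Stokes equation with compact density, Comm. Pure Appl. Math. 51 (1998),
229--240.

\bibitem{XY} Z. Xin, W. Yan, On blowup of classical solutions to the compressible
Navier-Stokes equations, Comm. Math. Phys. 321 (2013), 529--541.

\bibitem{ZF} T. Zhang, D. Fang, Existence and uniqueness results for viscous,
heat-conducting 3-D fluid with vacuum, J. Partial Differential Equations 21
(2008), 347--376.

\end{thebibliography}

\end{document}
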